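\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\N{{\mathbb N}}
\def\M{{\mathbb M}}
\def\mK{\mathcal{K}}
\def\mJ{\mathcal{J}}
\def\mG{\mathcal{G}}
\def\mS{\mathcal{S}}
\def\mT{\mathcal{T}}
\def\mR{\mathcal{R}}
\def\mE{\mathcal{E}}
\def\bL{\mathbf{L}}
\def\Tr{\mathrm{Tr}\,}
\def\dv{\mathrm{div}\,}
\def\ad{\mathrm{ad}}
\def\HS{\mathrm{HS}}
\def\semi{\mathrm{sc}}
\def\eps{\varepsilon}
\def\nn#1{[\![#1]\!]}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\parindent 0pt
\parskip 3pt

\title{\textbf{Moment matching in total variation distance\\
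for the spectrum of random matrices without densities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare in total variation the joint laws of all the eigenvalues of two
Wigner-type matrices. The entries may have different variances and may have
atoms: each law only has to dominate a multiple of the Lebesgue measure on
some interval. We prove that the distance is smaller than any given power of
$1/N$ as soon as enough moments of the entries agree. For generalized Wigner
matrices we deduce a polynomial development of the law of the spectrum,
contiguity to the Gaussian ensemble, and a Four Moment Theorem for all bounded
measurable test functions.
\end{abstract}

\section{Introduction}

This paper deals with the universality of the spectrum of a random matrix when
the error is measured in total variation. For two finite signed measures on the
same space we write
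$$
d_{TV}(\mu,\nu)=\sup_{\|f\|_\infty\le1}\Big|\int f\,d(\mu-\nu)\Big|.
$$
Let $W$ be an $N\times N$ real symmetric or complex Hermitian matrix whose
entries are independent up to the symmetry, centred, and have variances of order
one. We denote by $\mu_W$ the joint law of the $N$ ordered eigenvalues of
$W/\sqrt N$. We ask to what extent $\mu_W$ is determined by finitely many
moments of the entries.

The first answer is the Four Moment Theorem of Tao and Vu \cite{TV}, soon
followed by the Green function comparison theorem of Erd\H{o}s, Yau and Yin
\cite{EYY1}. Both concern test functions which involve a few eigenvalues and
which are smooth on a scale slightly below the spacing $1/N$. Landon, Lopatto
and Marcinek \cite{LLM} extended the comparison to statistics such as the
largest gap. Zhang \cite{Z} matched an arbitrary number of moments and reached
the scale $N^{-3/2+\eps}$. As he explains, the resolvent expansion stops there,
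because $N^{-3/2}$ is the amount by which a single entry moves an eigenvalue.

A second class of results uses the reverse heat flow of \cite{EPRSY}. It
approximates the law of the whole matrix by a law with a Gaussian component, so
it puts no restriction on the test function. In this way Bourgade \cite{Bo}
obtained the universality of the smallest gaps. The price is that the entries
must have smooth densities. A Gaussian component is also assumed in \cite{BLZ},
where the maximum of the characteristic polynomial is compared with the Gaussian
one up to a tight error. Statements in total variation for the whole spectrum
are known for invariant ensembles \cite{BFG}, but there the joint density of the
eigenvalues is explicit.

Here we remove both the restriction on the test function and the need for a
density. We assume that each real coordinate $x_e$ of $W$ satisfies
\begin{equation}\label{doeblin}
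\P(x_e\in A)\ge c_0\,\mathrm{Leb}(A\cap J_e)\qquad\mbox{for all Borel sets }A,
\end{equation}
where $J_e$ is an interval of fixed length. Apart from moment bounds, the rest
of the law is arbitrary. For instance, the entries may be uniform on an
interval, or they may be signs of which a small fixed proportion has been
blurred. Our main result says that, if the first $r$ moments of the entries of
two such Wigner-type matrices agree, then
$$
d_{TV}(\mu_W,\mu_{W'})\le C\,N^{2-(r+1)/2000}.
$$
The laws of the two matrices may be mutually singular, and the limiting density
of the eigenvalues may have several bands or cusps. When the rows have the same
total variance we go further: $\mu_W$ is a polynomial perturbation of the
Gaussian law up to any power of $1/N$, it is always contiguous to that law, and
four matching moments give $d_{TV}(\mu_W,\mu_{W'})\to0$. Some regularity is
unavoidable, since for discrete entries $\mu_W$ is discrete. We do not claim
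that (\ref{doeblin}) is necessary.

The starting point is the method by which Bally and Caramellino \cite{BC}
develop the error in Prohorov's central limit theorem in total variation. Under
(\ref{doeblin}) they split each variable as in \cite{Nu}, and they use the
smooth part as the noise of a Malliavin-type calculus. The derivatives produced
by the Lindeberg replacement are then removed by integration by parts. For a sum
of $n$ variables, each derivative comes with a factor $n^{-1/2}$. For the
spectrum no such factor is visible: one entry moves each of the $N$ eigenvalues
by $N^{-1/2}$ spacings, and this is a displacement of order one in $\R^N$. We
create a small factor by using the invariance under conjugation. Up to a
commutator with $W$, which does not affect the spectrum, a change of one entry
is replaced by a much smaller change spread over the smooth coordinates. This is
reminiscent of the Weyl--von Neumann theorem. The main point is that the
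divergence of the resulting vector field is small too, and this comes from an
exact cancellation.

The consequences of the comparison theorem rely on known tools: the coupling of
Dyson Brownian motions from \cite{BEYY}, the diagonalization of their
fluctuations by Chebyshev polynomials \cite{CD}, and a Harnack inequality of the
type introduced in \cite{Wa}.

\section{Main results}

Let $\M$ be the space of the real symmetric ($\beta=1$) or complex Hermitian
($\beta=2$) matrices of size $N$, with scalar product $\Tr AB$ and norm $|A|$.
We use the orthonormal basis $(E_e)$ formed by $e_ae_a^*$, by
$(e_ae_b^*+e_be_a^*)/\sqrt2$ and, if $\beta=2$, by
$i(e_ae_b^*-e_be_a^*)/\sqrt2$, with $a<b$.

An \emph{ensemble} is a sequence, indexed by $N$, of matrices $W=\sum_ex_eE_e$
with independent centred coordinates. If $\beta=2$, the two coordinates attached
to a pair $a<b$ have the same variance. We set $H=W/\sqrt N$ and
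$S_{ab}=\E|H_{ab}|^2$. In the following hypotheses the constants depend neither
on $e$ nor on $N$.

\begin{itemize}
\item[(H1)] $\E|x_e|^p\le C_p$ for every $p$.
\item[(H2)] (\ref{doeblin}) holds with $c_0>0$ and with open intervals $J_e$ of
length $\delta_0>0$.
\item[(H3)] The solution of $-1/m_a(z)=z+\sum_bS_{ab}m_b(z)$, with
$\mathrm{Im}\,m_a>0$, is uniformly bounded on $\mathrm{Im}\,z>0$.
\end{itemize}

By (H1) and (H2), $S_{ab}$ is of order $1/N$ and the intervals $J_e$ lie in a
fixed compact set. (H3) is the usual assumption on the variances of a
Wigner-type matrix \cite{AEK}. Our main theorem is the following.

\begin{theorem}\label{th-match}
Let $r\ge2$ and let $W,W'$ satisfy (H1)--(H3). If $\E(x_e^k)=\E((x'_e)^k)$ for
all $e$ and all $k\le r$, then
$$
d_{TV}(\mu_W,\mu_{W'})\le C\,N^{2-(r+1)/2000},
$$
where $C$ depends only on $r$ and on the constants in (H1)--(H3).
\end{theorem}

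We have not tried to optimize the exponent. The other results concern
generalized Wigner matrices.

\begin{definition}
An ensemble is {\rm balanced} if it satisfies (H1) and (H2) and if the sums
$\sum_bS_{ab}$ are all equal to the same number $1+O(1/N)$.
\end{definition}

In this case $m_a$ is the Stieltjes transform of a semicircle law, so (H3)
holds. The Gaussian ensemble $G$ (GOE or GUE), whose coordinates have variance
$2/\beta$, is balanced. We write $\Gamma_N=\mu_G$.

\begin{theorem}\label{th-dev}
Let $W$ be balanced and let $\sigma,M>0$. There exist symmetric polynomials
$p_N$ on $\R^N$, of degree at most $N^\sigma$, such that
$d_{TV}(\mu_W,p_N\Gamma_N)\le CN^{-M}$.
\end{theorem}

The polynomial $p_N$ is a truncated Hermite series, see (\ref{pN}). To identify
the limit of the distance, let $\semi$ be the semicircle law on $[-2,2]$ and let
$T_j(2\cos\theta)=2\cos j\theta$. For $x\in\R^N$ we set
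$$
L_j(x)=\sum_{k=1}^NT_j(x_k)-N\int T_j\,d\semi,\qquad \bL=(L_j)_{j\ge1}\in\R^\N .
$$
The space $\R^\N$ carries the product topology.

\begin{theorem}\label{th-lim}
Let $W,W'$ be balanced ensembles with the same $\beta$. Then $\mu_W$ and
$\mu_{W'}$ are mutually contiguous, and the laws of $\bL$ under them are tight.
If these laws converge, along a subsequence, to $Q$ and $Q'$, then along this
subsequence
$$
d_{TV}(\mu_W,\mu_{W'})\longrightarrow d_{TV}(Q,Q').
$$
\end{theorem}

\begin{corollary}\label{cor-four}
Let $W,W'$ be balanced. Suppose that $x_e$ and $x_e'$ have the same variance for
every $e$, and the same third and fourth moments for every off-diagonal $e$.
Then $d_{TV}(\mu_W,\mu_{W'})\to0$.
\end{corollary}

\begin{remark}
Let $\beta=1$ and let $x_e/\sqrt2$ be $0$ with probability $2/5$ and uniform on
$[-\sqrt5,\sqrt5]$ otherwise. The first four moments are Gaussian. So every
limit theorem in law for the eigenvalues of the GOE holds for this diluted
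matrix, for example the one in \cite{FTW} for the gaps of size $N^{-3/2}$. The
fourth moment cannot be dropped from Corollary \ref{cor-four}: for identically
distributed off-diagonal entries, $L_2=\Tr H^2-N$ has the asymptotic variance
$2(\E|W_{12}|^4-1)$.
\end{remark}

Section \ref{sect-comp} contains the proof of Theorem \ref{th-match}, with two
technical lemmas postponed to the appendices. The remaining statements are
proved in Section \ref{sect-asym}.

\section{Comparison in the total variation distance}\label{sect-comp}

In this section $W$ satisfies (H1)--(H3). We single out one index, denoted by
$*$, and we freeze $x_*$ at a deterministic value $x$ with $|x|\le N^{1/10}$.
Probabilities refer to the other coordinates, but our functions are defined on
subsets of $\M$, so they can also be differentiated in $x_*$. We set
$$
\eta=N^{-1/50},\qquad \rho=\eta^{1/2},\qquad \eps=\eta^{1/40}=N^{-1/2000}.
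$$
We will choose a large integer $M$ in terms of $r$, and then $K$ in terms of
$M$. We write $A\lesssim B$ for $A\le CB$. Here $C$ may depend on $r,M,K$, on
the constants in (H1)--(H3) and on the orders of the derivatives and moments
involved, but not on $N$, $*$ or $x$. We always assume that $N$ is large.

\subsection{Malliavin calculus based on a splitting of the entries}

By (H2), for $e\ne*$ we may construct $x_e$ together with a Bernoulli variable
$\chi_e$ of parameter $c_0\delta_0$, in such a way that $x_e$ is uniform on
$J_e$ given $\chi_e=1$. The pairs $(\chi_e,x_e)$ are independent. Since the
monomials are linearly independent on any interval, there exist
$q_{e,k}\in C_c^\infty(J_e)$ with
\begin{equation}\label{dual}
\int q_{e,k}(y)\,y^l\,dy=\mathbf 1_{k=l},\qquad 0\le k,l\le K.
\end{equation}
Their derivatives can be taken bounded uniformly in $e$, because the $J_e$ are
bounded translates of one interval. We define
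$$
q_e=\sum_{k=0}^K\E(x_e^k)\,q_{e,k},\qquad
Z_e=c_0^{-1}\chi_e\,q_e(x_e)-1\quad(e\neq*),\qquad Z_*=-1,
$$
and we denote by $Z$ the operator on $\M$ with $ZE_e=Z_eE_e$. The weights
$1+Z_e$ may be negative. They are chosen so that
\begin{equation}\label{orth}
\E(Z_e\,x_e^k)=0,\qquad e\ne*,\quad 0\le k\le K.
\end{equation}

All the functions below may depend on $\chi=(\chi_e)$. For a vector field
$X=\sum X_eE_e$ we denote by $DX$ its differential, and we set
$\dv X=\Tr DX$ and $\partial_X\Psi=D\Psi[X]$. We say that $X$ is
\emph{admissible} if $X_*=0$ and if, for $e\neq*$, $X_e$ vanishes whenever
$\chi_e=0$ or $x_e\notin\mathrm{supp}\,q_e$. Let $X$ be admissible, and let $X$
and $\Psi$ be smooth with bounded derivatives. Integrating over each $J_e$ we
get $\E\,\dv(\Psi X)=0$, that is,
\begin{equation}\label{ibp}
\E(\partial_X\Psi)=-\E(\Psi\,\dv X).
\end{equation}
For arbitrary smooth fields we also have
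\begin{equation}\label{comm}
\partial_X\dv X'=\dv(\partial_XX')-\Tr(DX'\,DX).
\end{equation}

We now introduce a localization. Let $\ad A=HA-AH$ and consider the operator
$$
\mK=(1+\eta^{-2}\ad^2)^{-1}
$$
on $\M$, which satisfies $0<\mK\le1$. In an eigenbasis of $H$ it damps the
matrix elements between eigenvalues at a distance larger than $\eta$. Let $f_a$
be the probability density whose Stieltjes transform is $m_a$. By
\cite[Theorem 4.1]{AEK}, the $f_a$ are uniformly bounded, uniformly
$1/3$-H\"older on $\R$, and supported in a fixed interval. For $i=1,2$, let
$\mG_i$ be the set of all $W\in\M$ such that
\begin{align}
&\Big|h(H)_{ab}-\mathbf 1_{a=b}\int hf_a\Big|\le iN^{-1/10}
\quad\mbox{for all $a,b$ and all $1$-Lipschitz $h:\R\to[-1,1]$},\label{G1}\\
&\|\mK^{1/2}Z\mK^{1/2}\|\le i\,\eta^{1/4}.\label{G2}
\end{align}
We call a smooth function on $\M$ \emph{tame} if, for each $j\ge0$, its
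derivatives of order $j$ are $\lesssim N^{C_j}$, with $C_j$ independent of $M$
and $K$.

\begin{lemma}\label{lem-good}
For every $M$ one can choose $K$ so that $\P(W\notin\mG_1)\lesssim N^{-M}$.
There is a tame function $\Theta:\M\to[0,1]$ which equals $1$ in a neighbourhood
of $\mG_1$ and is supported in the interior of $\mG_2$.
\end{lemma}

The proof is in Appendix \ref{app-good}. For a given $r$ we will use finitely
many moments of finitely many tame functions, and all our bounds are fixed
powers of $N$. We take $M$ so large that the contribution of $\mG_1^c$ to these
moments is smaller than those bounds.

We measure directions with the norm $|A|_*=|A-A_*E_*|+\rho|A_*|$, so that
$|A|\le|A|_*/\rho$. For a smooth map $\Psi$ with values in a normed space we
set, at each point,
$$
\nn{\Psi}_j=\max_{0\le i\le j}\ \sup_{|A_1|_*,\dots,|A_i|_*\le1}
\|D^i\Psi[A_1,\dots,A_i]\|.
$$
Unless we say otherwise, matrices carry the norm $|\cdot|$ and operators on $\M$
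carry the operator norm. Let $X$ be a vector field whose component $X_*$ is
constant. We write $a_j(X)$ for $\nn X_j$ computed with $|\cdot|_*$, and
$h_j(X)$ for $\nn{DX}_j$ computed with the Hilbert--Schmidt norm. For two such
fields, $D(\partial_XX')=\partial_X(DX')+DX'\,DX$, and the ranges of $DX$ and
$DX'$ are orthogonal to $E_*$. So the Leibniz rule gives
\begin{equation}\label{rules}
\begin{array}{c}
\nn{\partial_X\Psi}_j\lesssim a_j(X)\nn\Psi_{j+1},\qquad
\nn{\Tr(DX'\,DX)}_j\lesssim h_j(X)h_j(X'),\smallskip\\
h_j(\partial_XX')\lesssim a_j(X)h_{j+1}(X')+a_{j+1}(X')h_j(X).
\end{array}
\end{equation}
The next lemma plays the role of Meyer's inequality.

\begin{lemma}\label{lem-meyer}
Let $X$ be admissible and tame, and let $p$ be a power of $2$. Then
\begin{equation}\label{meyer}
\|\dv X\|_{2p}^2\lesssim\|\dv(\partial_XX)\|_p+\|\Tr(DX)^2\|_p .
\end{equation}
Moreover, let $\alpha\le1$ be a fixed power of $N$. If
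$a_j(X)+h_j(X)\lesssim\alpha$ on $\mG_1$ for every $j$, then
$\|\dv X\|_{2p}\lesssim\alpha$.
\end{lemma}

\textbf{Proof.} By (\ref{ibp}),
$$
\E(\dv X)^{2p}=-(2p-1)\,\E\big((\dv X)^{2p-2}\,\partial_X\dv X\big).
$$
H\"older's inequality and (\ref{comm}) give (\ref{meyer}). The field
$\partial_XX$ is again admissible and tame. So for $p=1$ the same identity reads
$\E(\dv X)^2=\E\,\Tr(DX)^2$, which is $\lesssim\alpha^2$ under the last
hypothesis. By (\ref{rules}), $\partial_XX$ satisfies this hypothesis with
$\alpha^2$. We conclude from (\ref{meyer}) by induction on $p$. $\square$

\subsection{An isospectral vector field}

For a fixed $X\in\M$, let $\mJ_X$ be the operator $A\mapsto D\mK[A]X$ on $\M$,
the derivative being taken with respect to $W$. We write $\mJ=\mJ_{E_*}$.

\begin{lemma}\label{lem-K}
$(i)$ At every point of $\M$,
$$
\|D^j\mK[A_1,\dots,A_j]\|\lesssim\prod_{i=1}^j\frac{|A_i|}{\eta\sqrt N},\qquad
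\|D^j\mJ_X[A_1,\dots,A_j]\|_\HS\lesssim
\frac{|X|}{\eta}\prod_{i=1}^j\frac{|A_i|}{\eta\sqrt N}.
$$
$(ii)$ If (\ref{G1}) holds with $i=2$, then for all $e$ and $X$
$$
|\mK^{1/2}E_e|^2\lesssim\eta,\qquad
\|\mJ_X\|_\HS\lesssim\eta^{-1/2}|\mK^{1/2}X|,\qquad
\|\mK^{-1/10}\mJ\mK^{-1/10}\|_\HS\lesssim1 .
$$
$(iii)$ Under the same condition, $|\Tr\mJ^2|\lesssim\eta^{1/3}$.
\end{lemma}

The proof is in Appendix \ref{app-K}. On $\mG_2$, (\ref{G2}) shows that
$$
\mS=(1+\mK Z)^{-1}=1-\mK^{1/2}(1+\mK^{1/2}Z\mK^{1/2})^{-1}\mK^{1/2}Z
$$
exists and has a bounded norm. In the interior of $\mG_2$ we define
$$
R=\mS\mK E_*,\qquad Y=(1+Z)R,\qquad V=E_*-Y.
$$
The field $Y$ is admissible because of the factor $1+Z$.

\begin{proposition}\label{prop-field}
In the interior of $\mG_2$ the following hold.

$(i)$ $\partial_VF=0$ for every smooth function $F$ which depends only on the
spectrum.

$(ii)$ For every $j$, $a_j(V)+a_j(Y)\lesssim\rho$ and $h_j(V)=h_j(Y)\lesssim1$.

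$(iii)$ $|\Tr(DY)^2|\lesssim\eps^2$.
\end{proposition}

\textbf{Proof.} $(i)$ We have $R=\mK(E_*-ZR)$, that is,
$R+\eta^{-2}\ad^2R=E_*-ZR$. Hence $V=\eta^{-2}\ad^2R$. This is the commutator of
$H$ with the skew-adjoint matrix $\eta^{-2}\ad R$, so it is tangent to the
conjugacy class of $W$.

$(ii)$ In Lemma \ref{lem-K}$(i)$, each direction with $|A|_*\le1$ contributes a
factor at most $(\rho\eta\sqrt N)^{-1}\le\eta^2$. Together with Lemma
\ref{lem-K}$(ii)$, this gives $\nn\mK_j\lesssim1$ and
$\nn{\mK E_*}_j\lesssim\rho$. Since $Z$ does not depend on $x_*$, we have
$\nn Z_j\lesssim1$, and then $\nn\mS_j\lesssim1$. Therefore
$\nn R_j+\nn Y_j\lesssim\rho$. As $Y_*=0$ and $|E_*|_*=\rho$, the bounds on
$a_j$ follow.

Let $\Delta$ be the diagonal operator with entries $(\partial_eZ_e)R_e$.
Differentiating $(1+\mK Z)R=\mK E_*$ we obtain
\begin{equation}\label{DY}
DY=\Delta+(1+Z)\,\mS\big(\mJ-\mJ_{ZR}-\mK\Delta\big).
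\end{equation}
In the Hilbert--Schmidt norm, $\nn\Delta_j\lesssim\nn R_j\lesssim\rho$. By Lemma
\ref{lem-K}, in the same norm, $\nn\mJ_j\lesssim1$ and
$\nn{\mJ_{ZR}}_j\lesssim\eta^{-1/2}\nn{ZR}_j\lesssim1$. So $h_j(Y)\lesssim1$.

$(iii)$ We have $R=\mK^{1/2}(1+\mK^{1/2}Z\mK^{1/2})^{-1}\mK^{1/2}E_*$, so
$|\mK^{1/2}ZR|\lesssim\eta^{3/4}$ and $\|\mJ_{ZR}\|_\HS\lesssim\eta^{1/4}$. Set
$$
\tilde Z=\mK^{1/10}Z\mK^{1/10},\qquad \tilde\mJ=\mK^{-1/10}\mJ\mK^{-1/10}.
$$
Then $\|\tilde\mJ\|_\HS\lesssim1$, and the three lines theorem gives
$$
\|\tilde Z\|\le\|\mK^{1/2}Z\mK^{1/2}\|^{1/5}\|Z\|^{4/5}\lesssim\eta^{1/20}=\eps^2.
$$
Since $(\mS-1)\mJ=-\mS\mK^{9/10}\tilde Z\tilde\mJ\mK^{1/10}$, we deduce from
(\ref{DY}) that $\|DY-(1+Z)\mJ\|_\HS\lesssim\eps^2$. Finally,
$$
\Tr\big((1+Z)\mJ\big)^2=\Tr\big((\mK^{1/5}+\tilde Z)\tilde\mJ\big)^2
=\Tr\mJ^2+O(\eps^2),
$$
and we apply Lemma \ref{lem-K}$(iii)$. $\square$

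\subsection{Integration by parts and estimate of the weights}

We can now show that each derivative in a single entry gains the factor $\eps$,
whatever the size of the derivatives of the test function.

\begin{proposition}\label{prop-key}
Let $F\in C_c^\infty(\M)$ depend only on the spectrum, with $|F|\le1$. Let
$\varphi(x)$ be the value of $\E(F\Theta)$ when $x_*=x$. Then
$$
|\varphi^{(n)}(x)|\lesssim\eps^n,\qquad n\le r+1,\quad|x|\le N^{1/10}.
$$
\end{proposition}

\textbf{Proof.} We define $\Psi_0=\Theta$ and $\Psi_{n+1}=\dv(\Psi_nV)$. These
functions are tame and are supported in the support of $\Theta$. There we have
$\partial_{E_*}F=\partial_YF$, by Proposition \ref{prop-field}$(i)$. So
(\ref{ibp}) gives
$$
\frac d{dx}\E(F\Psi_n)=\E(\Psi_n\partial_YF)+\E(F\partial_{E_*}\Psi_n)
=\E(F\Psi_{n+1}).
$$
Hence $\varphi^{(n)}=\E(F\Psi_n)$, and it is enough to prove that
$\E|\Psi_n|\lesssim\eps^n$.

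Set $g_i=\partial_V^i\dv V$. We have
$\Psi_{n+1}=\partial_V\Psi_n+g_0\Psi_n$, and $\Psi_0=1$ near $\mG_1$. So on
$\mG_1$ the weight $\Psi_n$ is a universal linear combination of products
$g_{i_1}\cdots g_{i_l}$ with $\sum_k(i_k+1)=n$. By H\"older's inequality, we are
reduced to proving that, for $p$ a power of $2$,
\begin{equation}\label{gi}
\|\mathbf 1_{\mG_1}g_i\|_{2p}\lesssim\eps^{i+1}.
\end{equation}

\textbf{Case 1:} $i=0$. Let $X=\Theta Y$, so that $g_0=-\dv X$ on $\mG_1$. By
(\ref{rules}) and Proposition \ref{prop-field}$(ii)$, the field $\partial_XX$
satisfies the hypothesis of Lemma \ref{lem-meyer} with $\alpha=\rho$. Then
(\ref{meyer}) and Proposition \ref{prop-field}$(iii)$ give
$\|\dv X\|_{2p}^2\lesssim\rho+\eps^2\lesssim\eps^2$.

\textbf{Case 2:} $i\ge1$. Let $V_l=\partial_V^lV$. By (\ref{rules}) and
induction, $a_j(V_l)\lesssim\rho^{l+1}$ and $h_j(V_l)\lesssim\rho^l$. Repeated
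use of (\ref{comm}) yields
$$
g_i=\dv V_i-\sum_{l=0}^{i-1}\partial_V^{\,i-1-l}\,\Tr(DV_l\,DV).
$$
Since $V_*=1$ is constant, $\Theta V_i$ is admissible. Lemma \ref{lem-meyer}
gives $\|\mathbf 1_{\mG_1}\dv V_i\|_{2p}\lesssim\rho^i\le\eps^{i+1}$. If $i=1$,
the sum equals $\Tr(DY)^2=O(\eps^2)$. If $i\ge2$, each of its terms is
$O(\rho^{i-1})$ by (\ref{rules}), and $\rho^{i-1}=\eps^{20(i-1)}\le\eps^{i+1}$.
This proves (\ref{gi}). $\square$

\subsection{Proof of Theorem \ref{th-match}}

The first $N$ power sums define a homeomorphism from the set of ordered spectra
onto its image. So the distance may be computed with the test functions
$F=f(\Tr W,\dots,\Tr W^N)$, where $f\in C_c^\infty(\R^N)$ and $|f|\le1$.

We replace the coordinates of $W$ by those of $W'$ one at a time. All the
intermediate matrices have the same variances, and they satisfy (H1)--(H3) with
the same constants. Consider the step in which $x_*$ is replaced by $x'_*$, and
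let $\phi(x)$ be the expectation of $F$ when this coordinate equals $x$. By
Lemma \ref{lem-good}, $|\phi(x)-\varphi(x)|\lesssim N^{-M}$ for
$|x|\le N^{1/10}$. Let $\pi$ be the Taylor polynomial of $\varphi$ at $0$, of
degree $r$. By Proposition \ref{prop-key} its coefficients are bounded, and for
every $x\in\R$
$$
|\phi(x)-\pi(x)|\lesssim\eps^{r+1}|x|^{r+1}+N^{-M}
+|x|^r\,\mathbf 1_{|x|>N^{1/10}}.
$$
The moment condition gives $\E\pi(x_*)=\E\pi(x_*')$. Using (H1), we get
$|\E\phi(x_*)-\E\phi(x'_*)|\lesssim\eps^{r+1}$. There are at most $N^2$ steps,
and the result follows. $\square$

\section{Asymptotic behaviour of balanced ensembles}\label{sect-asym}

Let $-2=\gamma_0<\dots<\gamma_N=2$ be such that each interval
$I_k=(\gamma_{k-1},\gamma_k]$ has semicircle mass $1/N$. An ordered
configuration $x\in\R^N$ is called \emph{$\sigma$-rigid} if
$$
|x_k-\gamma_k|\le N^{\sigma-2/3}\min(k,N+1-k)^{-1/3}\qquad\mbox{for all }k.
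$$
We set $\nu_x=\sum_k\delta_{x_k}-N\semi$. We use two known facts on the spectrum
$x$ of a balanced ensemble.

\begin{itemize}
\item[(R)] For all $\sigma,M>0$, $x$ is $\sigma$-rigid with probability
$1-O(N^{-M})$. See \cite{EYY2}, and \cite[Theorem 7.6]{EKYY} under (H1).
\item[(T)] For every $f\in C_c^\infty(\R)$, the sequence $\nu_x(f)$ is tight.
This is contained in the central limit theorem of Li and Xu \cite{LX}, whose
mean and variance are bounded for fixed $f$.
\end{itemize}

These results are stated for row sums equal to $1$. Multiplying $H$ by a number
$1+O(1/N)$ affects neither of them.

\subsection{Extraction of a Gaussian component and proof of Theorem \ref{th-dev}}

Let $W(t)$ be the matrix Ornstein--Uhlenbeck process, so that $W(t)$ has the law
of $e^{-t/2}W(0)+(1-e^{-t})^{1/2}G$. It preserves the class of balanced
ensembles, uniformly in $t$. We denote by $P_t$ the Markov kernel which it
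induces on the spectrum. It is reversible with respect to $\Gamma_N$. Starting
from two diagonal matrices, the Cameron--Martin formula and the Cauchy--Schwarz
inequality give, for a constant $C_t$,
\begin{equation}\label{CM}
d_{TV}(\delta_xP_t,\delta_yP_t)\le C_t\sqrt N|x-y|,\qquad
(P_tf(x))^2\le e^{C_tN|x-y|^2}P_t(f^2)(y).
\end{equation}

\begin{lemma}\label{lem-div}
Let $W$ be balanced and let $M>0$. For every sufficiently small $t>0$ there is a
balanced ensemble $W^0$, whose law has a density, such that
$d_{TV}(\mu_W,\mu_{W^0}P_t)\lesssim N^{-M}$.
\end{lemma}

\textbf{Proof.} Choose $r$ so that the bound in Theorem \ref{th-match} is
$O(N^{-M})$. We look for $W(0)$ such that the coordinates of $W(t)$ and $W$ have
the same first $r$ moments; a similar construction appears in \cite{Z}. This
condition is a triangular system for the moments of the coordinates of $W(0)$.
Its solution is $\E(x_e^k)+d_{e,k}$, with $d_{e,0}=d_{e,1}=0$ and
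$d_{e,k}=O(t)$ uniformly in $e$.

We take $K=r$ in (\ref{dual}) and we add the signed measure
$\sum_kd_{e,k}q_{e,k}(y)\,dy$ to the law of $x_e$. For small $t$ the result is a
probability law which satisfies (\ref{doeblin}) with $c_0/2$ and has the
required moments. The variances of $W(0)$ are a linear combination of those of
$W$ and $G$, with coefficients adding up to $1$, so $W(0)$ is balanced. Theorem
\ref{th-match} applies to $W$ and $W(t)$. We take $W^0=W(t/2)$ and we rename
$t/2$ as $t$. $\square$

\medskip

\textbf{Proof of Theorem \ref{th-dev}.} By Lemma \ref{lem-div} and (R), we may
replace $\mu_W$ by $(\mathbf 1_\mR\mu_{W^0})P_{2t}$, where $\mR$ is the set of
the $(\sigma/4)$-rigid configurations. For $x,y\in\mR$ we have
$N|x-y|^2\lesssim N^{\sigma/2}$, and $\Gamma_N(\mR)\ge1/2$. We integrate the
second inequality in (\ref{CM}) over $y\in\mR$ and we obtain
$$
|P_tf(x)|\le e^{CN^{\sigma/2}}\|f\|_{L^2(\Gamma_N)},\qquad x\in\mR .
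$$
So $(\mathbf 1_\mR\mu_{W^0})P_t=g\Gamma_N$, with
$\|g\|_{L^2(\Gamma_N)}\le e^{CN^{\sigma/2}}$.

We regard $g$ as a function of the Gaussian matrix and we write its Hermite
expansion $g=\sum_{m\ge0}g_m$. The expansion commutes with conjugation, so $g_m$
is a symmetric polynomial of degree at most $m$ in the eigenvalues. By
reversibility, the density at time $2t$ is $\sum_me^{-mt/2}g_m$. We set
\begin{equation}\label{pN}
p_N=\sum_{m\le N^\sigma}e^{-mt/2}g_m .
\end{equation}
The remainder has $L^2(\Gamma_N)$ norm at most
$\exp(CN^{\sigma/2}-tN^\sigma/2)$. $\square$

\subsection{The traces along the Dyson Brownian motion}

From now on, rigid means $(1/100)$-rigid, and $n=[N^{1/20}]$. We first control
the growth of $L_j$ in $j$.

\begin{lemma}\label{lem-tight}
For a balanced ensemble and every $\lambda>1$, the sequence of random variables
$\sup_j\lambda^{-j}|L_j|$ is tight.
\end{lemma}

\textbf{Proof.} For every sequence of signs $\xi=(\xi_j)$, the series
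$\sum_j\xi_j\lambda^{-j}T_j$ defines an analytic function near some interval
$[-a,a]$, with $a>2$ independent of $\xi$. Let $f_\xi\in C_c^\infty(\R)$ agree
with it on $[-a,a]$. We take the signs independent and uniform. If $\|H\|\le a$
and $\lambda^{-j}|L_j|>A$ for some $j$, then $|\nu_x(f_\xi)|>A$ for at least one
of the two values of $\xi_j$. Hence
$$
\P\big(\sup_j\lambda^{-j}|L_j|>A\big)\le\P(\|H\|>a)
+2\,\E_\xi\,\P\big(|\nu_x(f_\xi)|>A\big).
$$
We let $N\to\infty$ and then $A\to\infty$. The right hand side tends to zero by
(R), (T), Fatou's lemma and dominated convergence. $\square$

\medskip

If the initial eigenvalues are distinct, the spectrum of $W(t)/\sqrt N$ has the
law of the unique strong solution of
\begin{equation}\label{DBM}
dx_k=\sqrt{\frac2{\beta N}}\,dB_k
+\Big(\frac1N\sum_{l\ne k}\frac1{x_k-x_l}-\frac{x_k}2\Big)dt,
\end{equation}
and the particles never collide \cite[Section 4.3]{AGZ}. Suppose that $W(0)$ is
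balanced. We apply (R), with $\sigma=1/200$, on a grid of times of mesh
$N^{-10}$, and we use Weyl's inequality between the points of the grid. We find
that, with probability tending to one, $x(t)$ is rigid for all $t$ in a given
bounded interval. This remains true if the initial law is bounded by a constant
multiple of $\mu_{W(0)}$.

A rigid configuration lies in $[-2-N^{-1/2},2+N^{-1/2}]$. On this interval
$|T_j^{(i)}|\lesssim j^{2i}$ for $j\le n$, and
$|\nu_x(f)|\lesssim N^{1/100}\sup|f'|$. Let
$U_j(2\cos\theta)=\sin((j+1)\theta)/\sin\theta$, with $U_{-1}=0$. The $U_j$,
$j\ge0$, are orthonormal in $L^2(\semi)$, and for $j\ge1$
$$
T_j'=jU_{j-1},\quad T_j=U_j-U_{j-2},\quad aU_{j-1}(a)=U_j(a)+U_{j-2}(a),
$$
$$
\int\frac{U_{j-1}(a)-U_{j-1}(b)}{a-b}\,\semi(db)=U_{j-2}(a),\qquad
\int T_j''\,d\semi=j\,\mathbf 1_{j\ \mathrm{even}}.
$$
By It\^o's formula, the drift of $L_j(x(t))$ is
$$
\frac1{2N}\sum_{k,l}\frac{T_j'(x_k)-T_j'(x_l)}{x_k-x_l}
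-\frac12\sum_kx_kT_j'(x_k)+\Big(\frac1\beta-\frac12\Big)\frac1N\sum_kT_j''(x_k),
$$
where the quotient means $T_j''(x_k)$ if $k=l$. We insert
$\sum_k\delta_{x_k}=N\semi+\nu_x$. The terms of order $N$ cancel. The linear
terms of the first two sums give $-\frac j2L_j$. The terms which contain both
$\nu_x$ and a factor $1/N$ are $O(j^8N^{1/50-1})$. So, as long as $x$ is rigid
and $j\le n$,
\begin{equation}\label{modes}
dL_j=-\frac j2(L_j-\ell_j)\,dt
+\sqrt{\frac2{\beta N}}\sum_kT_j'(x_k)\,dB_k+O(N^{-1/2})\,dt,
\qquad\ell_j=\Big(\frac2\beta-1\Big)\mathbf 1_{j\ \mathrm{even}}.
\end{equation}

Let $O_t$ be the Ornstein--Uhlenbeck semigroup on $\R^\N$ given by
$$
O_t(z,\cdot)=\bigotimes_{j\ge1}
\mathcal N\Big(\ell_j+e^{-jt/2}(z_j-\ell_j),\ \frac{2j}\beta(1-e^{-jt})\Big),
$$
and let $Q^G$ be its invariant product measure.

\begin{lemma}\label{lem-OU}
Let $W^0$ be balanced and have a density. Suppose that the law of $\bL$ under
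$\mu_{W^0}$ converges to $Q_0$. Then its law under $\mu_{W^0}P_t$ converges to
$Q_0O_t$. For $t>0$ this measure is equivalent to $Q^G$, and it is continuous in
$t$ for the distance $d_{TV}$.
\end{lemma}

\textbf{Proof.} For fixed $i,j$, the bracket of the martingales in (\ref{modes})
has the derivative $\frac2\beta j^2\mathbf 1_{i=j}+o(1)$ on rigid
configurations. So these martingales converge to independent Brownian motions,
independent of the initial condition, and the first claim follows. By Lemma
\ref{lem-tight}, $Q_0$-almost every $z$ grows more slowly than any exponential.
For such $z$ and $t>0$, Kakutani's criterion shows that $O_t(z,\cdot)$ is
equivalent to $Q^G$. The last claim follows from the strong continuity of $O_t$
on $L^1(Q^G)$. $\square$

\medskip

The next proposition turns the weak convergence of the traces into convergence
in total variation.

\begin{proposition}\label{prop-merge}
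Let $\pi_N,\pi_N'$ be probability measures, each bounded by a constant multiple
of the spectral law of a balanced ensemble which has a density. Suppose that the
laws of $\bL$ under $\pi_N$ and $\pi'_N$ converge to the same limit. Then
$d_{TV}(\pi_NP_s,\pi_N'P_s)\to0$ for every $s>0$.
\end{proposition}

\textbf{Proof.} We couple $x(0)\sim\pi_N$ and $y(0)\sim\pi_N'$ in such a way
that $\Delta_j=L_j(x)-L_j(y)$ tends to zero in probability at time $0$, for each
$j$. We then solve (\ref{DBM}) for $x$ and $y$ with the same Brownian motions,
and we set $u=x-y$. By (\ref{CM}), it is enough to prove that
$N|u(s/2)|^2\to0$ in probability. We may work on the event that both paths are
rigid on $[0,s]$. There, $N|u|^2\lesssim N^{1/50}$ and
$\sum_k|u_k|\lesssim N^{1/100}$. Subtracting the two equations gives
\begin{equation}\label{energy}
\frac d{dt}N|u|^2=-N|u|^2-\mE,\qquad
\mE=\sum_{k\ne l}\frac{(u_k-u_l)^2}{(x_k-x_l)(y_k-y_l)}\ge0 .
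\end{equation}
Let $\tilde u$ be the function equal to $Nu_k$ on $I_k$, and write
$\tilde u=\sum_{i\ge0}c_iU_i$ in $L^2(\semi)$. Then $N|u|^2=\sum_ic_i^2$.

We first treat $i\ge n$. For $\lambda=1-1/n$, $a=2\cos\theta$ and
$b=2\cos\theta'$, consider the Poisson kernel
$$
\Pi(a,b)=\sum_{i\ge0}\lambda^iU_i(a)U_i(b)
=\frac{1-\lambda^2}{|1-\lambda e^{i(\theta-\theta')}|^2\,
|1-\lambda e^{i(\theta+\theta')}|^2}
\lesssim\frac1{n\,(|a-b|+n^{-2})^2}.
$$
The bound holds because the denominator is at least
$(1-\lambda)^4+\lambda^2(a-b)^2$. If $a\in I_k$ and $b\in I_l$, rigidity gives
$(x_k-x_l)(y_k-y_l)\lesssim(|a-b|+n^{-2})^2$. Therefore
$$
\sum_{i\ge n}c_i^2\lesssim\sum_i(1-\lambda^i)c_i^2
=\frac12\iint\Pi(a,b)\,(\tilde u(a)-\tilde u(b))^2\,\semi(da)\,\semi(db)
\lesssim\frac\mE n .
$$

Now let $1\le j\le n$. Both $c_{j-1}$ and $\Delta_j/j$ have the form
$\sum_ku_k\bar U_k$, where $\bar U_k$ is an average of $U_{j-1}$ over points
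within distance $N^{-1/2}$ of $\gamma_k$. So they differ by
$O(N^{1/100}j^3N^{-1/2})=O(N^{-1/3})$. By (\ref{modes}),
$$
\Delta_j(t)=e^{-jt/2}\Delta_j(0)+r_j(t).
$$
Here $r_j$ is the sum of a term $O(N^{-1/2})$ and of a stochastic integral,
which we stop when rigidity fails. The quadratic variation of this integral is
$O(j^8\sup|u|^2/N)=O(1/N)$. So $\E(r_j(t)^2)\lesssim1/N$ on our event.

By (\ref{energy}), $|u|$ is decreasing and $\int_0^s\mE\,dt\lesssim N^{1/50}$.
We integrate the above bounds over $[s/4,s/2]$ and we get
$$
N|u(s/2)|^2\lesssim\sum_{j\le n}e^{-js/4}\Delta_j(0)^2
+\sum_{j\le n}\int_{s/4}^{s/2}r_j(t)^2dt+nN^{-2/3}+\frac{N^{1/50}}n ,
$$
with a constant depending on $s$. The first sum tends to zero in probability, by
the choice of the coupling and by Lemma \ref{lem-tight} with $\lambda<e^{s/8}$.
The second one has expectation $O(n/N)$, and the last two terms tend to zero.
$\square$

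\subsection{Proof of Theorem \ref{th-lim} and of Corollary \ref{cor-four}}

\textbf{Proof of Theorem \ref{th-lim}.} Tightness follows from Lemma
\ref{lem-tight}. We work along a subsequence on which the limits $Q,Q'$ exist.
By Lemma \ref{lem-div}, we may assume that $\mu_W=\mu_{W^0}P_t$ and
$\mu_{W'}=\mu_{W'^0}P_t$, with the same $t>0$. Passing to a further subsequence,
we may also assume that the laws of $\bL$ at time $0$ converge to $Q_0$ and
$Q_0'$. We set $Q_\tau=Q_0O_\tau$ and $Q'_\tau=Q'_0O_\tau$. By Lemma
\ref{lem-OU}, $Q=Q_t$ and $Q'=Q'_t$, and these two measures are equivalent.

We write $\|\cdot\|_+$ for the mass of the positive part of a signed measure. We
claim that, for every $c>0$,
\begin{equation}\label{plus}
\limsup_N\|\mu_W-c\mu_{W'}\|_+\le\|Q-cQ'\|_+ .
\end{equation}
Fix $s\in(0,t)$, and let $\nu$ be the minimum of the measures $Q_{t-s}$ and
$cQ'_{t-s}$. Its mass $|\nu|$ is positive. We couple
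$x\sim\mu_{W^0}P_{t-s}$ with a variable $\Xi\sim Q_{t-s}$ so that
$\bL(x)-\Xi\to0$ in probability. We keep $x$ with probability
$(d\nu/dQ_{t-s})(\Xi)$. This defines a measure
$\pi_N\le\mu_{W^0}P_{t-s}$ of mass $|\nu|$, under which the law of $\bL$
converges to $\nu$. In the same way we construct
$\pi_N'\le c\mu_{W'^0}P_{t-s}$, with the same mass and the same limit.

Proposition \ref{prop-merge} applies to $\pi_N/|\nu|$ and $\pi'_N/|\nu|$. Since
$$
\mu_W-c\mu_{W'}\le(\mu_W-\pi_NP_s)+(\pi_NP_s-\pi_N'P_s),
$$
the left hand side of (\ref{plus}) is at most
$1-|\nu|=\|Q_{t-s}-cQ'_{t-s}\|_+$. We let $s\to0$ and we use the continuity in
Lemma \ref{lem-OU}. This proves (\ref{plus}).

For $c=1$ we get $\limsup d_{TV}(\mu_W,\mu_{W'})\le d_{TV}(Q,Q')$. The opposite
inequality for the lower limit holds because $d_{TV}$ decreases under the map
$\bL$ and is lower semicontinuous for the weak convergence. Finally, if
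$\mu_{W'}(A_N)\to0$, then (\ref{plus}) gives
$\limsup\mu_W(A_N)\le\|Q-cQ'\|_+$, which tends to zero as $c\to\infty$. Every
subsequence has a further subsequence to which the argument applies, and the
roles of $W$ and $W'$ are symmetric. So the two sequences are mutually
contiguous. $\square$

\medskip

\textbf{Proof of Corollary \ref{cor-four}.} By Theorem \ref{th-lim}, we only
have to check that $Q=Q'$ along every subsequence. Let $f\in C_c^\infty(\R^m)$.
For $k\ge1$ we have $|\partial_e^kL_j|\lesssim N^{-k/2}(1+\|H\|)^j$, and all the
moments of $\|H\|$ are bounded. So replacing one coordinate changes
$\E f(L_1,\dots,L_m)$ by $O(N^{-5/2})$ off the diagonal and by $O(N^{-3/2})$ on
the diagonal. The total change is $O(N^{-1/2})$. $\square$

\appendix

\section{Estimates for the operator $\mK$}\label{app-K}

We prove Lemma \ref{lem-K}.

\textbf{Proof of $(i)$.} On the space of all complex matrices $\ad$ is
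self-adjoint, and $\mK$ is the average of the two contractions
$(1\pm i\,\ad/\eta)^{-1}$. The derivative of $\ad$ in the direction $A$ is
$N^{-1/2}[A,\cdot]$, whose norm is at most $2|A|/\sqrt N$. The resolvent
identity gives the first bound. For the second one we also use
$\sum_e|[E_e,X]|^2\le4N|X|^2$, which follows from $\sum_eE_e^2\le N$. $\square$

\medskip

\textbf{Proof of $(ii)$.} Let $\lambda_k,\psi_k$ be the eigenvalues and an
orthonormal basis of eigenvectors of $H$, real if $\beta=1$. From now on we
write matrices in this basis. Let $\kappa(u)=(1+u^2)^{-1}$ and
$\kappa_{kl}=\kappa((\lambda_k-\lambda_l)/\eta)$, so that
$(\mK X)_{kl}=\kappa_{kl}X_{kl}$. The function $\kappa^{3/5}$ is integrable and
Lipschitz, and $N^{-1/10}=\eta^5$. So (\ref{G1}) gives
$$
\sum_k|\psi_k(a)|^2\,\kappa\Big(\frac{\lambda_k-z}\eta\Big)^{3/5}\lesssim\eta
\qquad\mbox{for all $a$ and all }z\in\R .
$$
If $e$ is attached to the pair $a\le b$, then
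$|(E_e)_{ml}|^2\le|\psi_m(a)\psi_l(b)|^2+|\psi_m(b)\psi_l(a)|^2$. Hence
\begin{equation}\label{count}
\frac1N\sum_k\kappa_{kl}^{3/5}\lesssim\eta,\qquad
\sum_{m,l}\kappa_{ml}^{3/5}|(E_e)_{ml}|^2\lesssim\eta .
\end{equation}
In particular $|\mK^{1/2}E_e|^2\lesssim\eta$.

We differentiate the formula
$\mK X=\frac12\int e^{-|t|}e^{itH/\eta}Xe^{-itH/\eta}dt$ and we find
$\mJ_X=\mT+\mT'$, where
$$
(\mT A)_{kl}=\frac1{\sqrt N}\sum_mb_{kml}A_{km}X_{ml},\qquad
(\mT'A)_{kl}=\frac1{\sqrt N}\sum_mb_{lmk}X_{km}A_{ml}.
$$
Here $b_{kml}=b(\lambda_k,\lambda_m,\lambda_l)$ and, with $u=(x-z)/\eta$ and
$v=(y-z)/\eta$,
$$
b(x,y,z)=\frac{\kappa(u)-\kappa(v)}{x-y}=-\frac1\eta(u+v)\,\kappa(u)\kappa(v).
$$
We regard $\mT$ and $\mT'$ as operators on all complex matrices, which can only
increase Hilbert--Schmidt norms. Since $(u+v)^2\le(1+u^2)(1+v^2)$, we have
$b_{kml}^2\le\eta^{-2}\kappa_{kl}\kappa_{ml}$. We also have
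$\kappa_{km}\ge\kappa_{kl}\kappa_{ml}/2$. So, for $\theta\in\{0,1/10\}$,
$$
\|\mK^{-\theta}\mT\mK^{-\theta}\|_\HS^2
\lesssim\frac1{N\eta^2}\sum_{k,m,l}
\kappa_{kl}^{1-4\theta}\kappa_{ml}^{1-2\theta}|X_{ml}|^2
\lesssim\frac1\eta\sum_{m,l}\kappa_{ml}^{1-2\theta}|X_{ml}|^2,
$$
and the same holds for $\mT'$. The case $\theta=0$ is the second bound in
$(ii)$. The case $\theta=1/10$, $X=E_*$, together with (\ref{count}), is the
third one. $\square$

\medskip

\textbf{Proof of $(iii)$.} We take $X=E_*$, so that $|X|=1$ and
$\sum_k|X_{kk}|\le\sqrt2$. If $\beta=2$, then $\Tr\mJ^2=\Tr(\mT+\mT')^2$. If
$\beta=1$, let $\tau$ denote the transposition. Then $\mT'=\tau\mT\tau$ and
$$
\Tr\mJ^2=\tfrac12\Tr\big((1+\tau)(\mT+\mT')^2\big)
=\Tr\mT^2+\Tr\mT\mT'+2\,\Tr\tau\mT^2 .
$$
The operator $\mT$ preserves the row index and $\mT'$ preserves the column
index. As $|b|\le1/\eta$, this gives
$$
|\Tr\mT\mT'|\le\frac1{N\eta^2}\Big(\sum_k|X_{kk}|\Big)^2,\qquad
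|\Tr\tau\mT^2|\le\frac1{N\eta^2}\sum_{k,m}|X_{km}|^2 .
$$
So in both cases $\Tr\mJ^2=\beta\,\Tr\mT^2+O(N^{-1}\eta^{-2})$, where
$$
\Tr\mT^2=\Tr(\mT')^2=\frac1N\sum_{k,m,l}b_{kml}\,b_{klm}\,|X_{ml}|^2 .
$$

Let $\mu_{ab}=\sum_k\psi_k(a)\overline{\psi_k(b)}\,\delta_{\lambda_k}$, a
measure of total variation at most $1$. The measure
$\sum|X_{ml}|^2\delta_{\lambda_m}\otimes\delta_{\lambda_l}$ equals
$\mu_{aa}\otimes\mu_{aa}$ if $*$ is diagonal. Otherwise it equals
$$
\tfrac12(\mu_{aa}\otimes\mu_{bb}+\mu_{bb}\otimes\mu_{aa})
\pm\mathrm{Re}(\mu_{ba}\otimes\mu_{ba}),\qquad a\ne b.
$$
The function $b(x,y,z)b(x,z,y)$ is bounded by $\eta^{-2}$, and its Lipschitz
constant is $O(\eta^{-3})$. We apply (\ref{G1}) to one variable at a time, with
a total error $O(\eta^2)$. The term with $\mu_{ba}$ disappears. With
$\bar f=\frac1N\sum_af_a$, we are left with an average of at most two integrals
of the form
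$$
\int f_b(z)\iint B(u,v)\,\bar f(z+\eta u)\,f_a(z+\eta v)\,du\,dv\,dz,
$$
where
$$
B(u,v)=(u+v)(u-2v)\,\kappa(u)\,\kappa(u-v)\,\kappa(v)^2 .
$$
We have $|B|\le\frac12(\kappa(u)+\kappa(u-v))\kappa(v)$, so
$|B|(1+|u|+|v|)^{1/3}$ is integrable. The densities are $1/3$-H\"older. So we
may replace their arguments by $z$, with an error $O(\eta^{1/3})$.

It remains to check that $\iint B=0$. Let $w=u-v/2$. Then
$$
(u+v)(u-2v)=w^2-\frac{9v^2}4,\qquad
\frac1{\kappa(u)}+\frac1{\kappa(u-v)}=2w^2+\frac{v^2+4}2 .
$$
We know that $\int\kappa(u)\kappa(u-v)\,du=2\pi/(v^2+4)$. Multiplying the second
identity by $\kappa(u)\kappa(u-v)$ and integrating, we get
$\int w^2\kappa(u)\kappa(u-v)\,du=\pi/2$. Therefore
$$
\iint B=\frac\pi2\int\Big(\frac{36}{v^2+4}-8\Big)\frac{dv}{(1+v^2)^2}
=\frac\pi2\Big(36\cdot\frac\pi9-8\cdot\frac\pi2\Big)=0 .\qquad\square
$$

\section{The localization in Lemma \ref{lem-good}}\label{app-good}

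\textbf{Condition (\ref{G1}).} We first leave $x_*$ random. Let $y=N^{-1/4}$ and
let $C_0$ be a large constant. The local law for Wigner-type matrices
\cite[Theorem 1.7]{AEK} and the usual bound on the norm give, outside an event
of probability smaller than any power of $1/N$,
$$
\|H\|\le C_0,\qquad
\max_{a,b}\ \sup_{|E|\le2C_0}
\big|(H-E-iy)^{-1}_{ab}-\mathbf 1_{a=b}\,m_a(E+iy)\big|\le N^{-1/4}.
$$
A function $h$ as in (\ref{G1}) differs by $O(y\log N)$ from its convolution
with the Cauchy density of parameter $y$. This convolution, evaluated at $H$, is
$$
\frac1{2\pi i}\int h(E)\big[(H-E-iy)^{-1}-(H-E+iy)^{-1}\big]dE .
$$
The region $|E|>2C_0$ contributes $O(y)$, and the same is true for the
corresponding integral of $m_a$. So the left hand side of (\ref{G1}) is
$O(N^{-1/4}\log N)$. Next, $|h(H)-h(H')|\le|H-H'|$ for any $1$-Lipschitz $h$,
and $|x_*|\le N^{1/10}$ outside an event of the same kind. So replacing $x_*$ by
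$x$ costs at most $2N^{-2/5}$. Hence (\ref{G1}) with $i=1$ fails with
probability smaller than any power of $1/N$.

Write $\mK_{ee'}$ for the entries of $\mK$ in the basis $(E_e)$. By Lemma
\ref{lem-K}$(ii)$ and $\mK\le1$, we deduce that for every $m$
\begin{equation}\label{diag}
\E\big(\max_e\mK_{ee}\big)^m\lesssim\eta^m .
\end{equation}

\textbf{Condition (\ref{G2}).} Let $A_e$ be $Z_e$ times the rank one operator
$\langle\mK^{1/2}E_e,\cdot\rangle\,\mK^{1/2}E_e$, so that
$\mK^{1/2}Z\mK^{1/2}=\sum_eA_e$. Under (\ref{G1}) we have
$\|A_*\|\lesssim\eta$. For $A=\sum_{e\ne*}A_e$ we write
\begin{equation}\label{trace}
\Tr A^{2m}=\sum_{e_1,\dots,e_{2m}\ne*}Z_{e_1}\cdots Z_{e_{2m}}\,
\mK_{e_1e_2}\cdots\mK_{e_{2m}e_1}.
\end{equation}
Suppose that an index $e$ occurs exactly once in a term. The operator $\mK$ does
not depend on $\chi$, and the other factors $Z_{e_i}$ are independent of
$(\chi_e,x_e)$. We expand the product of the entries of $\mK$ in the variable
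$x_e$, up to order $K$. By (\ref{orth}) and Lemma \ref{lem-K}$(i)$, the
expectation of the term is $O((\eta\sqrt N)^{-K-1})$. There are at most $N^{4m}$
terms. So, if $K$ is large in terms of $m$, their total contribution is
$O(\eta^m)$.

To handle the other terms, let $\xi_e=3e^{i\theta_e}$, where the $\theta_e$ are
auxiliary independent angles with the density
$$
\frac1{2\pi}\Big(1+2\sum_{j=2}^{2m}3^{-j}\cos j\theta\Big)\ge0 .
$$
Then $\E\xi_e=0$ and $\E\xi_e^j=1$ for $2\le j\le2m$. So the sum of the terms of
(\ref{trace}) in which every index is repeated is exactly
$\E_\xi\Tr(\sum_{e\ne*}\xi_eA_e)^{2m}$. We separate the real and imaginary parts
of $\xi_e$, we symmetrize, and we apply the noncommutative Khintchine inequality
\cite{LP}. This says that $\E\,\Tr(\sum\pm A_e)^{2m}\le C_m\Tr(\sum A_e^2)^m$
for independent uniform signs. Since
$\sum_eA_e^2\le C(\max_e\mK_{ee})\,\mK$, we obtain from (\ref{diag})
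$$
\E\,\Tr A^{2m}\lesssim N^2\eta^m,\qquad\mbox{hence}\qquad
\P\big(\|A\|>\tfrac12\eta^{1/4}\big)\lesssim N^2\eta^{m/2}.
$$
The choice $m=100(M+2)$ gives $\P(W\notin\mG_1)\lesssim N^{-M}$.

\textbf{The function $\Theta$.} If $|W-W'|\le1/N$, then $h(H)$, $Z$ and $\mK$
change by $O(1/N)$ in norm, and $\mK^{1/2}$ changes by $O(N^{-1/2})$. So the
$(1/N)$-neighbourhood of $\mG_1$ is contained in $\mG_2$. We take the indicator
function of the $1/(2N)$-neighbourhood of $\mG_1$, and we convolve it in each
coordinate with a smooth probability density supported in
$[-\frac1{8N^2},\frac1{8N^2}]$, obtained by rescaling a fixed one. The result
has the required properties, and its partial derivatives of order $j$ are
$O(N^{2j})$. $\square$

\end{document}
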